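\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{A sharp central limit theorem for spatial averages\\
of the KPZ equation in one and two dimensions}
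\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h$ be the Hopf--Cole solution to the KPZ equation on $\R^d$, $d\le2$, with flat initial data
and noise of any fixed strength. Let $\sigma_t$ be the standard deviation of $h(t,0)$, and set
$\ell_t=\sqrt{t\sigma_t}$. We prove that, as $t\to\infty$, the average of $h(t,\cdot)$ over $[0,N]^d$
satisfies a central limit theorem if and only if $N/\ell_t\to\infty$. Uniformly for large $t$, the
variance of the average is of order $\sigma_t^2(1+N/\ell_t)^{-d}$, and its total variation distance
to normality is $O((1+N/\ell_t)^{-d/2})$. For space-time white noise the criterion reads
$t=o(N^{3/2})$. In dimension two we use no exact formula, no weak-coupling limit, and no
hypothesis about scaling exponents.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $u$ solve the stochastic heat equation
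\begin{equation}\label{E:SHE}
  \partial_tu=\tfrac12\Delta u+u\,\eta\quad\text{on }(0,\infty)\times\R^d,\qquad u(0,\cdot)\equiv1,
\end{equation}
in the It\^o sense. Here $\eta=\phi*\xi$, where $\xi$ is space-time white noise and the convolution
is in space. We always assume that
\[
  \phi\in C_c^\infty(\R^d),\ \phi\ge0,\ \phi\not\equiv0,
  \qquad\text{or else}\qquad d=1\text{ and }\phi=\delta_0 .
\]
The size of $\phi$ is arbitrary and fixed. The field $\log u$ is the Hopf--Cole solution to the
Kardar--Parisi--Zhang equation \cite{KPZ}. By Jensen's inequality $\E\log u(t,0)$ is superadditive
in $t$, so $\gamma:=\lim_{t\to\infty}t^{-1}\E\log u(t,0)$ exists. Set
\[
  h(t,x):=\log u(t,x)-\gamma t,\qquad
  \cS_{N,t}:=N^{-d}\int_{[0,N]^d}h(t,x)\,\d x-\E h(t,0),
\]
with $\cS_{0,t}:=h(t,0)-\E h(t,0)$.

Chen, Khoshnevisan, Nualart and Pu \cite{CKNP}, building on Huang, Nualart and Viitasaari
\cite{HNV}, used the Malliavin--Stein method to prove a central limit theorem (CLT) for
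$\cS_{N,t}$ as $N\to\infty$ with $t$ fixed. Their error bounds grow exponentially in $t$, and their
time-dependent CLT, stated for $u$ itself, requires $t=o(\log N)$. Kim and Yi \cite{KY} likewise
study averages of $u$ over exponentially large windows. Later work in $d=1$ treats the KPZ
equation at bounded times \cite{BCW,CJ,GP}, or its infinite-time scaling limit \cite{CP}. In $d=2$,
the known limit theorems let the coupling tend to zero; see \cite{B+,CSZ}.

These results leave open how large the window has to be at time $t$. The scaling picture of
\cite{FV,KPZ} suggests an answer. A directed polymer pays energy $\ell^2/t$ to travel a distance
$\ell$ in time $t$, and it can gain energy of the order of the height fluctuations. So the
correlation length should be
\[
  \ell_t:=\sqrt{t\sigma_t},\qquad\text{where}\quad\sigma_t^2:=\Var h(t,0).
\]
We prove that $\ell_t$ is the exact threshold for the CLT when $d\le2$ (Theorem \ref{T:main}).
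The main case is $d=2$, where the growth exponent of $\sigma_t$ is unknown.

The proof has two parts. Theorem \ref{T:CLT} obtains the result in every dimension from a
regularity property of the fractional moments of $u$. Theorem \ref{T:reg} establishes that property
for $d\le2$, and rests on the following idea. In a short time interval, the noise contains an
exceptionally favorable region within reach of the polymer, yet the polymer normally does not use
it. The place where the polymer does go must therefore be favored by the earlier noise or by the
later noise. This makes its position partly predictable, and predictability raises the variance by
a power of $t$. Any positive power is enough in the marginal dimension $d=2$.

Several tools come from earlier work:
\begin{itemize}
\item Gaussian convexity is due to Ehrhard \cite{Ehr}, Paouris and Valettas \cite{PV}, and
W.-K.~Chen \cite{Chen}. It is applied to polymers in \cite{CNZ}.
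\item Coarse graining with fractional moments follows Comets and Vargas \cite{CV} and Lacoin
\cite{Lac}. Stopping a partition function at a high level appears in Junk and Lacoin \cite{JL}.
\item Lower bounds on the variance by orthogonal projection go back to Wehr and Aizenman
\cite{WA} and Newman and Piza \cite{NPi}.
\item Basu, Sidoravicius and Sly \cite{BSS} use record scales to obtain estimates up to constants
in first-passage percolation without knowing the exponents.
\end{itemize}

Throughout, $\cF_t$ and $\cF^t$ are generated by the noise before and after time $t$, and $p_t$ is
the heat kernel. Constants $c,C\in(0,\infty)$ depend only on $(d,\phi)$ unless stated otherwise,
and $a\asymp b$ means $cb\le a\le Cb$. Unit cubes are those of the lattice $\mathbb Z^d$.

\section{Main results}

Write $\widehat\cS_{N,t}:=\cS_{N,t}/\sqrt{\Var\cS_{N,t}}$.

\begin{theorem}\label{T:main}
Let $d\le2$. There are $t_*<\infty$ and $\kappa>0$ such that for all $t\ge t_*$ and $N\ge0$,
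\begin{gather}
  \Var\cS_{N,t}\asymp\sigma_t^2\,(1+N/\ell_t)^{-d},\qquad ct^\kappa\le\sigma_t\le Ct^{1/2},
  \label{E:var}\\
  d_{\rm TV}\big(\widehat\cS_{N,t},{\rm N}(0,1)\big)\le C\,(1+N/\ell_t)^{-d/2}.\label{E:TV}
\end{gather}
Moreover, for any sequences $t_n\to\infty$ and $N_n\ge0$,
\begin{equation}\label{E:iff}
  \widehat\cS_{N_n,t_n}\to{\rm N}(0,1)\text{ in distribution}
  \quad\Longleftrightarrow\quad N_n/\ell_{t_n}\to\infty .
\end{equation}
\end{theorem}

The first relation in \eqref{E:var} is Family--Vicsek scaling for spatial averages. It shows that
the limiting variance $\lim_{N\to\infty}N^d\Var\cS_{N,t}$ of \cite{CKNP} is of order
$\sigma_t^2\ell_t^d$. In $d=2$ the theorem gives the CLT whenever $t=o(N^{4/3})$. It also shows
that the CLT fails, at every coupling, on the diffusive window $N=\sqrt t$.

The proof goes through the fractional moment exponent
\[
  \psi(\theta):=\lim_{t\to\infty}t^{-1}\log\E\,\e^{\theta h(t,0)},\qquad0<\theta\le1 .
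\]
If $\psi>0$ on $(0,1]$, we define the \emph{energy scale} $\omega_t$ by
\begin{equation}\label{E:omega}
  t\,\psi(1/\omega_t)=1\qquad\text{for }t\ge t_0:=3\vee(1/\psi(1/2));
\end{equation}
see Section \ref{S:frac}. We call \eqref{E:SHE} \emph{regular} if $\psi>0$ on $(0,1]$ and, for some
$K,\kappa>0$ and every $t\ge t_0$,
\begin{equation}\label{E:reg}
  \omega_s\le K(s/t)^\kappa\omega_t\qquad\text{for all }s\in[t_0,t].
\end{equation}

\begin{theorem}\label{T:CLT}
Let $d\ge1$. If \eqref{E:SHE} is regular, then the conclusions of Theorem \ref{T:main} hold, and
$\sigma_t\asymp\omega_t$ for $t\ge t_*$.
\end{theorem}

\begin{theorem}\label{T:reg}
If $d\le2$, then \eqref{E:SHE} is regular.
\end{theorem}

Together these two theorems give Theorem \ref{T:main}. In the white noise case the scale is
explicit.

\begin{corollary}
Let $d=1$ and $\phi=\delta_0$. As $t\to\infty$, $\widehat\cS_{N,t}$ is asymptotically standard normal
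if and only if $t=o(N^{3/2})$, and
$d_{\rm TV}(\widehat\cS_{N,t},{\rm N}(0,1))\le Ct^{1/3}N^{-1/2}$.
\end{corollary}

\begin{proof}
Ghosal and Lin \cite{GL} proved that $t^{-1}\log\E[u(t,0)^\theta]\to(\theta^3-\theta)/24$ for all
$\theta>0$. Since $\psi(\theta)=O(\theta^2)$ by \eqref{E:psi} below, $\psi(\theta)=\theta^3/24$.
Hence $\sigma_t\asymp t^{1/3}$ and $\ell_t\asymp t^{2/3}$.
\end{proof}

We do not prove regularity for $d\ge3$, where it can hold only in strong disorder. We also do not
prove that $\log\sigma_t/\log t$ converges when $d=2$, or that the rate in \eqref{E:TV} is optimal.

\section{Preliminaries}

\subsection{Convex functionals and Stein's method}

A \emph{convex functional} is an $L^1(\Omega)$-limit of convex functions of finitely many Wiener
integrals. This class is closed under sums and integrals with nonnegative weights. We use two known
facts about a convex functional $X$.

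First, $X$ has the law of $\varphi(\mathsf Z)$, where $\mathsf Z$ is standard normal and $\varphi$ is
convex and nondecreasing. This is a consequence of Ehrhard's inequality \cite{Ehr}; see
\cite[Lemma 2.2]{Val}. Second, the nondecreasing function
\[
  G_X(\lambda):=\lambda^{-1}\log\E\,\e^{\lambda X},\qquad G_X(0):=\E X,
\]
is convex on $\R$, with the value $+\infty$ allowed \cite{Chen,FMP}. Its slope at $0$ is
$\frac12\Var X$, so for $\lambda>0$,
\begin{equation}\label{E:Chen}
  \Var X\le\frac2\lambda\big(G_X(\lambda)-\E X\big),\qquad
  \E\,\e^{-\lambda(X-\E X)}\le\e^{\lambda^2\Var X/2}.
\end{equation}

For convex functionals, Stein's bound reduces to a third moment.

\begin{proposition}\label{P:third}
If $X\in L^3(\Omega)$ is a convex functional with mean $0$ and variance $1$, then
$d_{\rm TV}(X,{\rm N}(0,1))\le36\,\E(X^3)$.
\end{proposition}

\begin{proof}
Write $X=\varphi(\mathsf Z)$, let $P_r$ be the Ornstein--Uhlenbeck semigroup, and set
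$\tau:=\varphi'\int_0^\infty\e^{-r}P_r\varphi'\,\d r$. Gaussian integration by parts gives
$\E[Xg(X)]=\E[g'(X)\tau(\mathsf Z)]$. Therefore
\[
  \E\tau(\mathsf Z)=1,\qquad\E(X^3)=2\Cov(X,\tau(\mathsf Z)),\qquad
  d_{\rm TV}(X,{\rm N}(0,1))\le2\E|\tau(\mathsf Z)-1|,
\]
the last by Stein's method \cite[Theorem 3.3.1]{NP}. Since $\varphi'$ is nonnegative and
nondecreasing, so is $\tau$.

Let $I_z:=\one\{\mathsf Z>z\}$. We have $\E[X\mid\mathsf Z>z]\ge0\ge\E[X\mid\mathsf Z\le z]$. By
monotonicity, the first term is at least $\E X_+=\frac12\E|X|$ if $\varphi(z)\ge0$, and otherwise the
second is at most $-\frac12\E|X|$. Hence
$\Cov(X,I_z)\ge\frac14\E|X|\cdot\E|I_z-\E I_z|$. Integrating against $\tau(\d z)$ gives
\[
  d_{\rm TV}(X,{\rm N}(0,1))\le4\,\E(X^3)/\E|X| .
\]
We may assume $\E(X^3)\le1$. By \eqref{E:Chen}, $\P\{X\le-a\}\le\e^{-a^2/2}$ for $a>0$. So
$\E|X|^3\le1+6\sqrt{\pi/2}\le9$, and $\E|X|\ge1/9$ by the Cauchy--Schwarz inequality.
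\end{proof}

\subsection{The directed polymer}

Let $Z(s,x;t,y)$ be the fundamental solution of \eqref{E:SHE}, multiplied by $\e^{-\gamma(t-s)}$. Set
\[
  W(s,x;t,y):=\frac{Z(s,x;t,y)}{p_{t-s}(y-x)},\qquad W_t(x,y):=W(0,x;t,y).
\]
For a finite measure $\mu$ put $Z_\mu(t):=\iint\mu(\d x)Z(0,x;t,y)\,\d y$, and let
$H_t:=\log Z_{\delta_0}(t)$. Then $H_t$ has the law of $h(t,0)$. We write $\<\cdot\>$ for the average
over the polymer path $B$ whose partition function is $Z_\mu(t)$.

The following facts are standard. For smooth $\phi$ they follow from the Feynman--Kac formula
\cite{BC}. For white noise see \cite{AJRS,AKQ}.
\begin{enumerate}
\item[(F1)] $Z$ is positive and continuous, and satisfies the Chapman--Kolmogorov identity. Its law
is invariant under translations and time reversal. After a stopping time the noise starts afresh.
\item[(F2)] (Shear invariance.) $W_t$ is a stationary field on $\R^d\times\R^d$. For a deterministic
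step function $v$, the variable $Z_\mu(t)\<\exp\int v\cdot\d B\>$ has the law of
$Z_\mu(t)\exp(\frac12\int|v|^2)$.
\item[(F3)] Adding a function $v$ to $\xi$ multiplies the weight of a path by
$\exp\int(\phi*v)(s,B_s)\,\d s$. So, by H\"older's inequality, the logarithm of any weighted
partition function is a convex functional, increasing in $\xi$. The mass of the paths that stay in a
ball up to time $t$ is continuous in $t$, and depends only on $\xi$ within a bounded distance of
that ball.
\item[(F4)] $\E\sup_{x,y\in[0,1]^d}W_1(x,y)<\infty$ and $\sup_{s\le1}\E|\log W_s(0,0)|<\infty$.
\end{enumerate}
We also use that increasing functionals of $\xi$ are nonnegatively correlated \cite{Pitt}.

Let $\Delta_t:=-\E\log W_t(0,0)$. If a random finite measure $\nu$ on $\R^d\times\R^d$ is independent
of the noise in $[s,t]$, then Jensen's inequality and (F2) give
\begin{equation}\label{E:J}
  \E\Big[\log\int W(s,x;t,y)\,\nu(\d x\,\d y)\ \Big|\ \nu\Big]\ge\log|\nu|-\Delta_{t-s},
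\end{equation}
where $|\nu|$ is the total mass. In particular $0\le-\E H_t\le\Delta_t$, and $\Delta$ is subadditive.
Define
\[
  \Gamma_t:=\log(\e+t)+\sup_{s\le t}\Delta_s,\qquad\text{so that }\Gamma_{Mt}\le2M\Gamma_t\text{ for }M\ge1.
\]

\subsection{Fractional moments}\label{S:frac}

In this subsection $\theta\in(0,1]$, and constants do not depend on $\theta$. Put
$a_t(\theta):=\E\,\e^{\theta H_t}$. By concavity of $x\mapsto x^\theta$, $a_t(\theta)$ is
supermultiplicative in $t$ and dominates $\E[W_t(0,0)^\theta]$. So $\psi$ exists, and it is convex and
nonnegative. Since $G_{H_t}$ is convex and $G_{H_t}(0)\le0$,
\begin{equation}\label{E:psi}
  \E[W_t(0,0)^\theta]\le a_t(\theta)\le\e^{t\psi(\theta)},\qquad
  \psi(\lambda\theta)\le\lambda^2\psi(\theta)\quad(0<\lambda\le1).
\end{equation}

\begin{lemma}\label{L:loc}
Let $B_s^*:=\sup_{r\le s}|B_r-B_0|$. For $0<s\le t$ and $R>0$,
\begin{equation}\label{E:loc}
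  \E\big[\big(Z_\mu(t)\<\one\{B_s^*>R\}\>\big)^\theta\big]\le C\e^{-c\theta R^2/s}\,\E[Z_\mu(t)^\theta].
\end{equation}
If $\mu=\delta_0$ and $t\psi(\theta)\le1$, then
\begin{equation}\label{E:disp}
  \E\<(B_t^*)^2\>\le Ct(\Gamma_t+1/\theta).
\end{equation}
\end{lemma}

\begin{proof}
Consider the event that one coordinate of $B$ increases by more than $a$ on a given interval of
length $r$. Bound its indicator by an exponential and use (F2) with $|v|=a/r$. This gives
\eqref{E:loc} for that event, with the factor $\e^{-\theta a^2/2r}$. If $B_s^*>R$, then for some
$i\ge0$ some coordinate changes by more than $cR2^{-i/4}$ on one of the $2^i$ dyadic subintervals of
$[0,s]$. Since $x\mapsto x^\theta$ is subadditive, we obtain the factor
$2d\sum_i2^i\exp(-c\theta R^22^{i/2}/s)$. This proves \eqref{E:loc} when $\theta R^2\ge s$, and
the other case is trivial.

Summing \eqref{E:loc} over shells of width $\sqrt{t/\theta}$ shows that
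$\e^{H_t}\<\exp(c(B_t^*)^2/t)\>$ has a bounded $\theta$-th moment. Jensen's inequality gives
\eqref{E:disp}.
\end{proof}

For a cube $Q$, let $b_t:=\E[Z_U(t)^\theta]$, where $U$ is the uniform probability on $Q$.

\begin{lemma}\label{L:box}
\begin{enumerate}
\item[(a)] $\E[Z_\mu(t)^\theta]\le2^db_t\sum_{Q'}\mu(Q')^\theta$, the sum being over a tiling by
translates of $Q$.
\item[(b)] Let $t\ge3$ and $t\psi(\theta)\le1$, and let $Q,Q'$ have side at most $10\sqrt{t/\theta}$.
For $s\le t$ and any probability measure $\mu$ on $Q$,
\[
  \E[Z_\mu(s)^\theta]+\E\sup_{Q\times Q'}W_t^\theta\le C\e^{C\theta\Gamma_t}.
\]
\item[(c)] Let $u_\mu(t,y):=\int\mu(\d x)Z(0,x;t,y)$, with $\mu$ either $\delta_0$ or Lebesgue measure.
For $t\ge2$, $\E\sup_{|y'-y|\le d}u_\mu(t,y')^\theta\le C\,\E[u_\mu(t+1,y)^\theta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By subadditivity, we may assume that $\mu$ is a probability measure on $Q$. Concavity and
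translation invariance give $\E[Z_\mu^\theta]\le\E[Z_{\mu*U}^\theta]$. Finally, $\mu*U$ is dominated
by the sum of $2^d$ translates of $U$.

(b) By (F2), we may take $Q=Q'$ centered at $0$ and of the largest allowed side. By \eqref{E:J},
\begin{equation}\label{E:gaussstart}
  \E[Z_{p_r}(s)^\theta]\le\e^{\theta\Delta_r}a_{r+s}(\theta).
\end{equation}
Since $U\le\e^{C/\theta}p_t$, this and (a) bound the first term. For the second, cut at times $1$
and $t-1$:
\[
  \sup_{x,y\in Q}Z(0,x;t,y)\le\zeta\zeta'\iint p_{2t}(x')Z(1,x';t-1,y')\,\d x'\,\d y',
\]
where
\[
  \zeta:=\sup_{x\in Q,\,x'}\frac{Z(0,x;1,x')}{p_{2t}(x')},\qquad
  \zeta':=\sup_{y',\,y\in Q}Z(t-1,y';t,y).
\]
The three factors are independent. Summing over pairs of unit cubes and using (F4) shows that
$\E\zeta$ and $\E\zeta'$ are at most $(t/\theta)^C\e^{C/\theta}$. The same bound holds for
$1/p_t(y-x)$ on $Q\times Q$, and its $\theta$-th power is at most $C\e^{C\theta\Gamma_t}$. Now apply
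\eqref{E:gaussstart}.

(c) In the same way, $\sup_{|y'-y|\le d}u_\mu(t,y')\le\zeta''\int u_\mu(t-1,z)p_2(y-z)\,\d z$, where
$\zeta''$ is independent of $\cF_{t-1}$ and $\E\zeta''\le C$. Apply \eqref{E:J} on $[t-1,t+1]$.
\end{proof}

\begin{lemma}\label{L:rec}
If $1\le s\le t$ and $t\psi(\theta)\le1$, then $\Gamma_t\le C\Gamma_s+C\theta^{-1}\log(\e t/s)$.
\end{lemma}

\begin{proof}
Let $\lambda:=\theta/2$ and $r\in[s,t]$, and let $Q$ be centered at $0$ with side $\sqrt{s/\lambda}$.
Let $m(Q')$ be the mass that $U$ sends to $Q'$ in time $r$. Lemma \ref{L:box}(a), with exponent
$\lambda$, gives $b_{nr}\le2^db_{(n-1)r}\sum_{Q'}\E[m(Q')^\lambda]$ and
$a_{nr}(\lambda)\le2^db_{nr}$. Since $\psi\ge0$, it follows that
$\sum_{Q'}\E[m(Q')^\lambda]\ge2^{-d}$.

Let $\overline W$ be the average of $W_r$ over $Q\times Q'$. Its law does not depend on $Q'$, and
$m(Q')\le\lambda^{-d/2}\e^{-{\rm dist}(Q,Q')^2/2r}\,\overline W$. Summing over $Q'$ yields
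$\E[\overline W{}^\lambda]\ge c(s/t)^{d/2}$.

In $W_{r+2s}(0,0)$, keep only the paths that lie in $Q$ at times $s$ and $s+r$. The Brownian bridge
density there is at least $\e^{-C/\lambda}|Q|^{-2}$. Applying \eqref{E:J} to the two outer intervals,
we get
\[
  \E[W_{r+2s}(0,0)^\lambda]\ge c\,\e^{-2\lambda\Delta_s}(s/t)^{d/2}.
\]
For $X=\log W_{r+2s}(0,0)$, we have $G_X(\theta)\le3/\theta$ by \eqref{E:psi}, and
$\E X\ge2G_X(\lambda)-G_X(\theta)$ by convexity. Hence
$\Delta_{r+2s}\le4\Delta_s+C\theta^{-1}\log(\e t/s)$. Times below $3s$ are covered by subadditivity.
\end{proof}

\subsection{The energy scale}\label{S:scale}

In this subsection we assume that $\psi>0$ on $(0,1]$. By \eqref{E:psi}, $\omega_t$ is well defined
by \eqref{E:omega}, is continuous, increases to infinity, and satisfies
$\omega_t\le\sqrt{t/s}\,\omega_s$ for $s\le t$. Set
\[
  \Lambda_t:=\Gamma_t+\omega_t,\qquad A_t:=\Lambda_t/\omega_t\ge1 .
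\]
By \eqref{E:Chen} and Lemma \ref{L:rec}, for $t_0\le s\le t$,
\begin{equation}\label{E:rec}
  \|H_t\|_2+\|\log W_t(0,0)\|_2\le C\Lambda_t,\qquad
  \Lambda_t\le C_0\Lambda_s+C_0\,\omega_t\log(\e t/s),
\end{equation}
with a constant $C_0\ge1$. Put $K_0:=2C_0$. Two consequences are
\begin{gather}
  A_t\le\tfrac12A_s+C\log(t/s)\quad\text{if }\omega_t=K_0\omega_s,\label{E:Arec}\\
  \Lambda_{3ks}\le C\Lambda_s+Ck^{2/3}\omega_s\quad\text{for }k\ge1.\label{E:short}
\end{gather}

\begin{lemma}\label{L:A}
If \eqref{E:reg} holds at a time $t$, then $A_t\le C(K,\kappa)$.
\end{lemma}

\begin{proof}
Define $\tau_j$ by $\omega_{\tau_j}=K_0^{-j}\omega_t$, for as long as this is possible. The last
$\tau_j$ is bounded by a constant, and $\log(t/\tau_j)\le C(K,\kappa)(1+j)$. Iterate \eqref{E:Arec}.
\end{proof}

The next lemma produces favorable regions of the noise.

\begin{lemma}\label{L:gain}
There is a constant $k_0$ with the following property. Let $k\ge k_0$, $t\ge t_0$ and
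$t\psi(\theta)\ge2k$, and put $\ell:=\sqrt{t/\theta}$.
\begin{enumerate}
\item[(a)] There is an increasing event $\cG$, determined by $\xi$ in $[t,2t]\times\{|x|\le C\ell\}$,
such that $\P(\cG)\ge c\e^{-k}$ and, for all $x,y$,
\[
  \E[\log W_{3t}(x,y)\mid\cG]\ge\frac k\theta-C\Big(\Gamma_t+\frac1\theta+\frac{|x|^2+|y|^2}t\Big).
\]
\item[(b)] There is a random point $\mathsf x$, determined by the noise in $[t,2t]$, such that
$|\mathsf x|\le C\e^k\ell$ and, for $x,y\in[0,1]^d$,
\[
  \E\log W_{3t}(\mathsf x+x,\mathsf x+y)\ge\frac k{2\theta}-C\Big(\Lambda_t+\frac1\theta\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be centered at $0$ with side $\ell$. Start paths from $U$ at time $t$. Let $m_r$ be the mass
of those that remain in the ball of radius $C_1\ell$ until time $t+r$. Define
\[
  \cG:=\Big\{\max_{r\le t}m_r\ge\e^{k/\theta}\Big\},\qquad
  \tau:=t\wedge\inf\{r:m_r\ge\e^{k/\theta}\}.
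\]
Consider a polymer of duration $T\ge t$ started in this way. By \eqref{E:loc}, we can fix $C_1$ so
that the paths that leave the ball within time $t$ contribute at most $\frac14b_T$ to $b_T$. For the
remaining paths we restart at $\tau$. By continuity $m_\tau\le\e^{k/\theta}$, and the ball meets
boundedly many translates of $Q$. So Lemma \ref{L:box}(a) gives, with $b_T^*:=\sup_{r\le T}b_r$,
\[
  \tfrac34b_T\le C_2\e^k\big(b_{T-t}+\P(\cG)\,b_T^*\big).
\]
Suppose $\P(\cG)\le\e^{-k}/(4C_2)$. Then $b_T^*\le\max(b_t^*,2C_2\e^kb^*_{T-t})$ for all $T\ge t$.
This forces $t\psi(\theta)\le k+\log(2C_2)$, which is false for large $k_0$.

On $\cG$, bound $Z(0,x;3t,y)$ from below by the paths that, between times $t$ and $t+\tau$, are
counted in $m_\tau$. Given the noise in $[t,t+\tau]$, apply \eqref{E:J} on $[0,t]$ and on
$[t+\tau,3t]$. Both intervals have length between $t$ and $2t$, so the heat kernels cost at most
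$C(1/\theta+(|x|^2+|y|^2)/t)$. This proves (a).

For (b), take $\lceil C\e^k\rceil$ independent translates of $\cG$, spaced $C\ell$ apart. With
probability at least $\frac12$ one of them occurs. Let $\mathsf x$ be the center of the translate that
occurs first in time, with ties broken by a fixed order. That time is a stopping time, so the
preceding argument applies. If none occurs, put $\mathsf x:=0$ and use \eqref{E:rec}.
\end{proof}

Finally, we show that the polymer is rarely in a favorable region. Define
\[
  V_r(t):=\frac{|B_{t+r}-B_t|^2}r+\log^+\sup W(t,x;t+r,y),
\]
where $x$ and $y$ range over the unit cubes that contain $B_t$ and $B_{t+r}$.

\begin{lemma}\label{L:path}
For the polymer of duration $T$ started at $0$, and $t_0\le r\le T$,
\[
  \int_0^{T-r}\E\<V_r(t)\>\,\d t\le CT\Lambda_r .
\]
\end{lemma}

\begin{proof}
Put $\theta:=1/(2\omega_r)$, and tile $\R^d$ by lattice cubes of side $\lceil\sqrt{r/\theta}\,\rceil$.
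Fix $v\in[0,r)$, and let $n:=\lfloor(T-v)/r\rfloor$ and $\Sigma:=\sum_{i=0}^{n-1}V_r(v+ir)$. Split
$\e^{H_T}\<\e^{\Sigma/8}\>$ according to the cubes visited at the times $v+ir$. A step from $Q$ to $Q'$
multiplies the mass by at most
\[
  C\e^{-c\,{\rm dist}(Q,Q')^2/r}\Big(1\vee\sup_{Q\times Q'}W\Big)^2 .
\]
Different steps are independent. By Lemma \ref{L:box}(b), the $\theta$-th moments of these factors
sum over $Q'$ to at most $\e^{C\theta\Lambda_r}$. The same bound holds for the initial piece by
\eqref{E:loc}, and for the final piece by Lemma \ref{L:box}(b). Thus
\[
  \E\big[(\e^{H_T}\<\e^{\Sigma/8}\>)^\theta\big]\le\e^{C(n+2)\theta\Lambda_r}.
\]
Since $-\E H_T\le(n+2)\Gamma_r$, Jensen's inequality gives $\E\<\Sigma\>\le C(n+2)\Lambda_r$.
Integrate over $v$.
\end{proof}

\section{The CLT and its threshold: Proof of Theorem \ref{T:CLT}}

In this section \eqref{E:SHE} is regular, constants may depend on $(K,\kappa)$, and $t$ is large.
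Write $\omega:=\omega_t$ and $\ell:=\sqrt{t\omega}$. By Lemma \ref{L:A}, $\Lambda_t\le C\omega$.

\begin{lemma}\label{L:upper}
For $s\le t$ and $N\ge0$,
\[
  \Var\cS_{N,s}\le C\omega^2(1+N/\ell)^{-d},\qquad\E(\cS_{N,s}^3)\le C\omega^3(1+N/\ell)^{-2d}.
\]
\end{lemma}

\begin{proof}
Write $h=h(s,x)$. By \eqref{E:psi} and \eqref{E:Chen}, $\E\,\e^{|h|/\omega}\le C$. For $R\ge1$ write
$\e^h=Z^{\rm in}+Z^{\rm out}$, where $Z^{\rm in}$ counts the paths that stay within distance $R\ell$ of
$x$. By time reversal and \eqref{E:loc}, $\E[(Z^{\rm out})^{1/\omega}]\le C\e^{-4aR^2}$ for a constant
$a>0$. Define
\[
  h^R:=\log\big(Z^{\rm in}+\e^{-2aR^2\omega}\big).
\]
Off an event of probability $C\e^{-aR^2}$, we have $h\ge-aR^2\omega$ and
$Z^{\rm out}\le\e^{-2aR^2\omega}$, and therefore $|h-h^R|\le\e^{-aR^2\omega}$. Also
$|h^R|\le|h|+2aR^2\omega+1$ always. Hence $\|h-h^R\|_3\le C\omega\e^{-cR^2}$.

By (F3), $h^R$ depends only on the noise within distance $R\ell+C$ of $x$. In a set of two or three
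points of diameter $D$, some point is at distance at least $D/2$ from the others. Taking $R$ of
order $D/\ell$, we find that the joint cumulant of $h(s,\cdot)$ at $j\in\{2,3\}$ points is at most
$C\omega^j\e^{-cD^2/\ell^2}$ in absolute value. Integrate this bound.
\end{proof}

\begin{lemma}\label{L:lower}
For all $N\ge0$, $\Var\cS_{N,t}\ge c\,\omega^2(1+N/\ell)^{-d}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a large constant. By \eqref{E:psi}, $t\psi(\lambda/\omega)\ge\lambda^2$. So Lemma
\ref{L:gain}(a) applies with time $t/3$, $\theta=\lambda/\omega$ and $k=\lambda^2/6$. For
$x\in[0,\ell]^d$, use $\e^{h(t,x)}\ge\int_{[0,\ell]^d}p_t(x-y)W_t(y,x)\,\d y$ and Jensen's inequality:
\[
  \E[h(t,x)\mid\cG]\ge\lambda\omega/6-C\omega ,
\]
with $C$ independent of $\lambda$. Fix $\lambda$ so that the right side is at least $\omega$. Since
$\E h(t,0)\le0$, we obtain $\Var\cS_{N,t}\ge\P(\cG)\,\omega^2$ for $N\le\ell$. For $N>\ell$, divide
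$[0,N]^d$ into $\lceil N/\ell\rceil^d$ equal cubes. The averages over these cubes are increasing
functionals, and so are nonnegatively correlated.
\end{proof}

\begin{lemma}\label{L:thin}
For every $\delta>0$ there is $C_\delta$ such that, for all large $t$, all $N\ge0$ and all $a>0$,
\[
  \P\{\cS_{N,t}\le-(C_\delta+a)\omega\}\le\e^{-a^2/2\delta}.
\]
\end{lemma}

\begin{proof}
Let $s:=(1-\ep)t$ and $Q:=[0,L\ell]^d$. By Chapman--Kolmogorov and Jensen,
\[
  h(t,x)\ge Y(x):=\log|Q|+\frac1{|Q|}\int_{x+Q}
  \big[h(s,y)+\log W(s,y;t,x)+\log p_{\ep t}(x-y)\big]\,\d y .
\]
We have $\E Y(x)\ge-C(\ep,L)\,\omega$. By Lemma \ref{L:upper}, \eqref{E:rec} and regularity,
\[
  \Var Y(x)\le CL^{-d}\omega^2+C\Lambda_{\ep t}^2\le C(L^{-d}+\ep^{2\kappa})\,\omega^2 .
\]
Choose $\ep$ and $L$ so that this is at most $\delta\omega^2$. The average of $Y$ over $[0,N]^d$ is a
convex functional that obeys the same two bounds. It is at most $\cS_{N,t}$, because
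$\E h(t,0)\le0$. Apply the second inequality in \eqref{E:Chen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:CLT}]
Lemmas \ref{L:upper} and \ref{L:lower} with $N=0$ give $\sigma_t\asymp\omega_t$, and so
$\ell_t\asymp\ell$. The same lemmas give the first part of \eqref{E:var}. The second part holds
because $ct^\kappa\le\omega_t\le Ct^{1/2}$. The lemmas also give
$\E(\widehat\cS_{N,t}^{\,3})\le C(1+N/\ell)^{-d/2}$. Since $\widehat\cS_{N,t}$ is a convex functional,
Proposition \ref{P:third} yields \eqref{E:TV}, and with it the sufficiency in \eqref{E:iff}.

Suppose now that $N/\ell$ stays bounded along a subsequence. There $\Var\cS_{N,t}\ge v\omega^2$ for
some $v>0$. Lemma \ref{L:thin} with $\delta=v/4$ shows that
$\limsup\P\{\widehat\cS_{N,t}\le-z\}\le\e^{-z^2}$ for all large $z$. This is smaller than the
standard normal tail, so the CLT fails.
\end{proof}

\section{Positivity of the moment exponent}

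This section and the next prove Theorem \ref{T:reg}, and in both $d\le2$. For the polymer of
duration $T$ started at $0$, write
\[
  F:=H_T,\qquad\mathsf f_t(y):=\log Z(0,0;t,y),\qquad\mathsf g_t(y):=\log\int Z(t,y;T,z)\,\d z .
\]
The polymer density of $B_t$ is $\exp(\mathsf f_t+\mathsf g_t-F)$.

\begin{proposition}\label{P:pos}
$\psi(\theta)>0$ for every $\theta\in(0,1]$.
\end{proposition}

\begin{proof}
Suppose $\psi(\theta)=0$, and let constants depend on $\theta$. Then $G_{H_t}(\theta)\le0$. For
$t\ge2$, Lemma \ref{L:rec}, \eqref{E:Chen} and \eqref{E:disp} give
\begin{equation}\label{E:frozen}
  \Gamma_t+\Var H_t\le C\log t,\qquad\E\<(B_t^*)^2\>\le Ct\log t .
\end{equation}

We first show that $-\E H_t\ge c\log t$. For $\lambda\in[\theta/2,\theta]$, let
$\d{\rm Q}:=\e^{\lambda H_t}\d\P/a_t(\lambda)$. The relative entropy of $\rm Q$ equals
$\lambda^2G_{H_t}'(\lambda)$, and it is at least half the squared $L^2$-norm of the $\rm Q$-mean of
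$\xi$. Let $\mu_s$ be the law of $B_s$ under $\E_{\rm Q}\<\cdot\>$. By (F3) and Gaussian integration by
parts, that mean at time $s$ is $\lambda\,\phi(-\,\cdot)*\mu_s$. By \eqref{E:loc}, $\mu_s$ gives mass
at least $\frac12$ to a ball of radius $C\sqrt s$. Hence
\[
  G_{H_t}'(\lambda)\ge c\int_0^t(1+s)^{-d/2}\,\d s\ge c\log t,
\]
and $-\E H_t\ge G_{H_t}(\theta)-G_{H_t}(\theta/2)\ge c\log t$.

So $\alpha:=\liminf_{t\to\infty}(-\E H_t/\log t)$ lies in $(0,\infty)$. Let $T\to\infty$ along a
sequence that attains it, and put $\lambda:=\theta/4$. By convexity,
$G_{H_s}(\lambda)\le\frac34\E H_s$. For $t\in[T/4,3T/4]$ and $y\in\mathbb Z^d$, define
\[
  X(y):=\sup_{Q_y}\mathsf f_t-\log p_{t+1}(y),\qquad X^*(y):=\sup_{Q_y}\mathsf g_t,
\]
where $Q_y$ is the unit cube at $y$. By Lemma \ref{L:box}(c) and \eqref{E:psi}, uniformly in $(t,y)$,
\begin{equation}\label{E:Xmom}
  \E\,\e^{\lambda X(y)}+\E\,\e^{\lambda X^*(y)}\le T^{-3\lambda\alpha/4+o(1)}.
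\end{equation}

The relative entropy of the polymer density of $B_t$ with respect to $p_t$ is nonnegative. That is,
$\<\mathsf f_t(B_t)-\log p_t(B_t)+\mathsf g_t(B_t)\>\ge F$. Define $y_t$ by $B_t\in Q_{y_t}$. Using
\eqref{E:frozen}, we get $\E\<X(y_t)+X^*(y_t)\>\ge\E F-C$. So one of the two terms has mean at least
$-(\alpha/2+o(1))\log T$.

Suppose it is the first, and let $\pi_t(y):=\E[\<\one\{y_t=y\}\>\mid\cF_t]$. Let $q$ be the probability
on $\mathbb Z^d$ proportional to $(1+|y|^2/(T\log T))^{-d}$. By \eqref{E:frozen},
$\E\<\log q(y_t)\>\ge-(1+o(1))\log T$. The inequalities of Jensen and Cauchy--Schwarz give
\[
  \exp\E\big\<\lambda X(y_t)+\log q(y_t)\big\>
  \le\Big(\E\sum_y\pi_t(y)^2\Big)\Big(\sum_yq(y)\,\E\,\e^{\lambda X(y)}\Big).
\]
With \eqref{E:Xmom}, this yields $\E\sum_y\pi_t(y)^2\ge T^{-1+\lambda\alpha/4+o(1)}$. In the other case
the same bound holds with $\cF^t$ in place of $\cF_t$.

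By (F3), the Malliavin derivative of $F$ at time $t$ is the polymer law of $B_t$ convolved with
$\phi(-\,\cdot)$. So the Clark--Ocone formula gives
$\Var F\ge c\int_0^T\E\sum_y\pi_t(y)^2\,\d t$, and likewise for the reversed filtration. Therefore
$\Var F\ge T^{\lambda\alpha/4+o(1)}$, which contradicts \eqref{E:frozen}.
\end{proof}

\section{Regularity: Proof of Theorem \ref{T:reg}}

By Proposition \ref{P:pos}, the results of Section \ref{S:scale} are available. The main estimate is
the following. Its exponent $\kappa$ does not depend on the starting scale.

\begin{proposition}\label{P:growth}
There are $\kappa>0$ and $s_0\ge t_0$ such that
$\omega_{Ms}\ge M^{2\kappa}\e^{-CA_s}\omega_s$ for all $s\ge s_0$ and $M\ge1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:reg}]
Call $s\ge s_0$ a \emph{record} if it maximizes $r^{-\kappa}\omega_r$ over $[s_0,s]$. Thus $s_0$ is a
record. At every record, \eqref{E:reg} holds with $K=(s_0/t_0)^\kappa$, so $A_s$ is bounded there by
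Lemma \ref{L:A}. By Proposition \ref{P:growth}, there is a constant $M_0$ such that
$(M_0s)^{-\kappa}\omega_{M_0s}\ge2s^{-\kappa}\omega_s$ at every record $s$. A maximizer of
$r^{-\kappa}\omega_r$ over $[s,M_0s]$ is again a record. It is at least $4s$, because
$\omega_r\le\sqrt{r/s}\,\omega_s$. So every interval $[t,M_0t]$ with $t\ge s_0$ contains a record, and
\eqref{E:reg} holds for all $t$ with a larger $K$.
\end{proof}

It remains to prove Proposition \ref{P:growth}. Fix $s$ and $M$, and put
\[
  T:=Ms,\qquad\omega:=\omega_s,\qquad k:=D\,(A_s+\omega^{-1}\log T),\qquad r_0:=3ks .
\]
The large constant $D$ is chosen in Section \ref{S:var}. We may assume that
\begin{equation}\label{E:ksmall}
  k\le c_*\log M,
\end{equation}
where $c_*$ is a small constant that does not depend on $D$. Indeed, choose $s_0$ so that
$\omega_{s_0}\ge2D/c_*$. If \eqref{E:ksmall} fails, then $\log s\le\Lambda_s$ gives $\log M\le CA_s$, and
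the proposition is trivial. By \eqref{E:short},
\begin{equation}\label{E:base}
  \Lambda_{r_0}+\log T\le CD^{-1/3}k\,\omega .
\end{equation}

Tile $\R^d$ by \emph{cells} of side $\sqrt{2ks\omega}$, identified with their centers. From now on
$y_t$ is the cell that contains $B_t$. Let $\mathbb P$ and $\mathbb E$ refer to the joint law of the
noise, the polymer path of duration $T$, and an independent time $t$ uniform in $[T/4,3T/4]$. By
Lemma \ref{L:path}, $\mathbb EV_r(t-a)\le C\Lambda_r$ for $t_0\le r\le T/8$ and $0\le a\le r$.

We also need an entropy bound. Given up to four times, let $\mathcal C$ be the set of paths that visit
the same unit cubes as $B$ at those times. By \eqref{E:disp}, the positions of these cubes have second
moments at most $CT^2$. So their entropy is at most $C\log T$; that is,
\begin{equation}\label{E:ent}
  -\mathbb E\log\<\one_{\mathcal C}\>\le C\log T .
\end{equation}

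\subsection{Selection of scales}

\begin{lemma}\label{L:windows}
For every $\ep>0$ there are $K_\ep,C_\ep$ and non-overlapping intervals
$[s_j,R_j]\subset[r_0,T/8]$ such that, with $m_j:=\log(R_j/s_j)$,
\begin{equation}\label{E:window}
  \omega_{R_j}\le K_\ep\,\omega_{s_j},\qquad\Lambda_{s_j}+\log T\le\ep\,m_j\,\omega_{s_j},
\end{equation}
and $\sum_jm_j\ge\frac12\log(T/8r_0)-C_\ep k$. The constants depend only on $(\ep,d,\phi)$.
\end{lemma}

\begin{proof}
Put $\tau_i:=r_0$ for $i\le0$. For $i>0$, let $\tau_i$ be the smaller of $T/8$ and the time at which
the energy scale reaches $K_0^i\omega_{r_0}$. Let $I$ be the first index with $\tau_I=T/8$. Set
\[
  \alpha_i:=(\Lambda_{\tau_i}+\log T)/\omega_{\tau_i},\qquad\mathsf m:=\log(T/8r_0).
\]
Then $\alpha_0\le Ck$ by \eqref{E:base}. By \eqref{E:Arec},
$\alpha_{i+1}\le\frac12\alpha_i+C\log(\tau_{i+1}/\tau_i)$ for $0\le i<I-1$. So for every integer
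$L\ge1$,
\[
  \sum_{-L<i<I}\alpha_i\le CLk+C_3\mathsf m .
\]
The intervals $[\tau_i,\tau_{i+L}]$, $-L<i<I$, have total logarithmic length $L\mathsf m$. Each
satisfies the first condition in \eqref{E:window} with $K_\ep=K_0^L$. Those that violate the second
have total logarithmic length at most $\ep^{-1}\sum_i\alpha_i$. Take $L:=\lceil2C_3/\ep\rceil$, discard
the violating intervals, and keep the residue class of $i$ modulo $L$ with the largest remaining
length.
\end{proof}

\subsection{The position of the polymer is partly predictable}

\begin{lemma}\label{L:test}
There are constants $\ep,c>0$ with the following property. Let $[s',R]\subset[r_0,T/8]$ satisfy
\eqref{E:window}, with $m=\log(R/s')$. Then there are an $\cF_{t-s'}$-measurable variable $Y(t,y)$ and
an $\cF^{t+s'}$-measurable variable $Y^*(t,y)$ such that, for each fixed $(t,y)$,
\[
  \E\big[\e^{Y(t,y)}\mid\cF_{t-R}\big]\le1,\qquad\E\big[\e^{Y^*(t,y)}\mid\cF^{t+R}\big]\le1,
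\]
while $\mathbb E[Y(t,y_t)+Y^*(t,y_t)]\ge cm$.
\end{lemma}

\begin{proof}
Write $\omega':=\omega_{s'}$ and $r:=3ms'/4$. By \eqref{E:window}, $m\ge1/\ep$. So for small $\ep$ we have
$s'\le r$ and $\e^{m/2}r\le R/4$. By \eqref{E:short}, \eqref{E:rec} and \eqref{E:window},
\begin{equation}\label{E:sizes}
  \Lambda_r+\log T\le C\ep^{1/3}m\omega',\qquad\Lambda_R\le CK_\ep\,m\omega' .
\end{equation}
Define
\[
  \Phi(y):=\E[\mathsf f_{t-r}(y)\mid\cF_{t-R}],\qquad\Phi^*(y):=\E[\mathsf g_{t+r}(y)\mid\cF^{t+R}].
\]

\emph{Step 1: the free energy exceeds $\max(\Phi+\Phi^*)$.} By (F2), the conditional law of
$\mathsf f_{t-r}(y)$ is that of
\[
  \log\int\e^{\mathsf f_{t-R}(z)}\,W(t-R,z;t-r,0)\,p_{R-r}(y-z)\,\d z .
\]
So $\Phi(y)+|y|^2/(2(R-r))$ is convex, and the same holds for $\Phi^*$. Also
$\int\e^{\Phi+\Phi^*}<\infty$ a.s., by Jensen's inequality. These two facts imply that
$\Psi:=\Phi+\Phi^*$ tends to $-\infty$ at infinity. Let $y^*$ be a measurable maximizer. Applying
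convexity at $y^*\pm z$ gives
\[
  \Psi(y^*+z)\ge\max\Psi-4|z|^2/R\qquad\text{for all }z .
\]

Apply Lemma \ref{L:gain}(b), with $\theta=1/\omega'$ and gain parameter $m/4$, to the noise in
$[t-r,t+r]$ recentered at $y^*$. This noise is independent of $y^*$. The resulting point satisfies
$|\mathsf x|^2\le CR\omega'$. With $Q:=y^*+\mathsf x+[0,1]^d$, Jensen's inequality gives
\[
  F\ge\iint_{Q\times Q}\big[\mathsf f_{t-r}(x)+\log Z(t-r,x;t+r,y)+\mathsf g_{t+r}(y)\big]\,\d x\,\d y .
\]
The cube $Q$ does not depend on the noise in $[t-R,t-r]\cup[t+r,t+R]$. Averaging over that noise
replaces $\mathsf f$ and $\mathsf g$ by $\Phi$ and $\Phi^*$. Therefore
\begin{equation}\label{E:step1}
  \E F\ge\E\max\Psi+\tfrac18m\omega'-C\Lambda_r .
\end{equation}

\emph{Step 2: the test variables.} For $\beta\in(0,1)$ let
\[
  L(y):=\log\iint\e^{\mathsf f_{t-R}(z)}\,Z(t-R,z;t-2r,x)\,p_r(y-x)\,\e^{-\beta|z-y|^2/R}\,\d z\,\d x .
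\]
Given $\cF_{t-R}$, this is a convex functional. Let $G$ be the conditional version of
$G_{L(y)-\Phi(y)}$. Dropping the last factor and applying \eqref{E:J} on $[t-2r,t-r]$ shows that
$G(0)\le\Delta_r$.

Next put $\theta:=1/\omega_R$ and $\nu(\d z):=\e^{\mathsf f_{t-R}(z)}p_{R-r}(y-z)\,\d z$. By \eqref{E:J},
$\log|\nu|\le\Phi(y)+\Gamma_R$. We can write
\[
  \e^{L(y)}=\int\nu(\d z)\,\e^{-\beta|z-y|^2/R}\int q_z(\d x)\,W(t-R,z;t-2r,x),
\]
where $q_z$ is a Gaussian law with variance at most $r$, and mean $y+\frac r{R-r}(z-y)$. Split both
integrals over cubes of side $\sqrt{R/\theta}$ and use Lemma \ref{L:box}(b). The $\theta$-th powers of
the Gaussian weights have a sum bounded in terms of $\beta$. Hence $G(\theta)\le C_\beta\Lambda_R$.

By convexity, $G(\delta\theta)\le\Delta_r+\delta C_\beta\Lambda_R$ for $\delta\in(0,1)$. So
\[
  Y(t,y):=\delta\theta\,\big(L(y)-\Phi(y)-\Delta_r-\delta C_\beta\Lambda_R\big)
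\]
satisfies the required exponential bound. Define $L^*$ and $Y^*$ in the same way, with time reversed
and $\mathsf g$ in place of $\mathsf f$.

\emph{Step 3: the tests are large along the polymer.} Let $\mathcal C$ correspond to the four times
$t\pm2r$ and $t\pm R$. The mass of $\mathcal C$ is $\e^F\<\one_{\mathcal C}\>$. Bound the kernel
$Z(t-2r,\cdot\,;t+2r,\cdot)$ by its supremum over the two unit cubes. Then compare the two remaining
integrals with $\e^{L(y_t)}$ and $\e^{L^*(y_t)}$. Since $|y_t-B_t|^2\le Cr\Lambda_r$, we obtain
\begin{align*}
  F+\log\<\one_{\mathcal C}\>\le{}&L(y_t)+L^*(y_t)+V_{4r}(t-2r)
  +C\big[V_{2r}(t-2r)+V_{2r}(t)+\Lambda_r\big]\\
  &+C\beta\big[V_R(t-R)+V_R(t)\big].
\end{align*}
By Lemma \ref{L:path} and \eqref{E:ent},
\[
  \mathbb E[L(y_t)+L^*(y_t)]\ge\E F-C(\Lambda_r+\log T+\beta\Lambda_R).
\]
Since $\Psi(y_t)\le\max\Psi$, combining this with \eqref{E:step1} gives
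\[
  \mathbb E[Y(t,y_t)+Y^*(t,y_t)]\ge\delta\theta
  \Big[\tfrac18m\omega'-C(\Lambda_r+\log T)-(C\beta+2\delta C_\beta)\Lambda_R\Big].
\]
In view of \eqref{E:sizes}, we can choose $\ep$, then $\beta$, then $\delta$ so small that the bracket
is at least $m\omega'/16$. Finally, $\theta\omega'\ge1/K_\ep$.
\end{proof}

Put $n:=M\Lambda_T/\omega$. Because $d\le2$, a ball of radius $\sqrt{T\Lambda_T}$ meets at most $Cn$
cells. By \eqref{E:ksmall}, $n\le2M^2A_s\le M^3$.

\begin{lemma}\label{L:set}
If $c_*$ is small, there are constants $c_1,c_2>0$, independent of $c_*$ and $D$, and random sets of
cells $\mathcal A_t$ such that
\[
  \mathbb P\{y_t\in\mathcal A_t\}\ge c_1,\qquad\E|\mathcal A_t|\le CnM^{-c_2}.
\]
Either every $\mathcal A_t$ is $\cF_{t-r_0}$-measurable, or every $\mathcal A_t$ is
$\cF^{t+r_0}$-measurable.
\end{lemma}

\begin{proof}
Let $\mathbf Y$ and $\mathbf Y^*$ be the sums of the variables of Lemma \ref{L:test} over the intervals
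of Lemma \ref{L:windows}. The intervals do not overlap, so successive conditioning gives
$\E\,\e^{\mathbf Y(t,y)}\le1$ and $\E\,\e^{\mathbf Y^*(t,y)}\le1$. By \eqref{E:ksmall},
$\sum_jm_j\ge\frac14\log M$. Hence one of the two sums, say $\mathbf Y$, satisfies
$\mathbb E\mathbf Y(t,y_t)\ge2c_2\log M$.

Let $w(y):=1+|y|^2/(T\Lambda_T)$. Then $\mathbb Ew(y_t)\le C$ by \eqref{E:disp}, and
\[
  \mathbb E\big[\e^{\mathbf Y(t,y_t)}w(y_t)^{-d}\big]\le\sum_yw(y)^{-d}\le Cn\le CM^3 .
\]
It follows that $\mathbb E[\mathbf Y(t,y_t)_+^2]\le C(\log M)^2$. By the Paley--Zygmund inequality,
$\mathbb P\{\mathbf Y(t,y_t)\ge c_2\log M\}\ge2c_1$ for some $c_1>0$. Take
\[
  \mathcal A_t:=\{y:\ \mathbf Y(t,y)\ge c_2\log M,\ w(y)\le C/c_1\}
\]
and apply Markov's inequality to $w(y_t)$ and to $\e^{\mathbf Y(t,y)}$.
\end{proof}

\subsection{A lower bound for the variance}\label{S:var}

\begin{proof}[Proof of Proposition \ref{P:growth}]
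We treat the first case of Lemma \ref{L:set}. In the second case, use the reversed filtration in the
last step.

Let $\cO$ be generated by the noise outside $[t-r_0,t+r_0]$. For a cell $y$, let $\cG_y$ be the event
of Lemma \ref{L:gain}(a) for this time interval, centered at $y$, with parameters $\theta=1/\omega$
and $k$. Let $F^\circ$ be the value of $F$ when $W(t-r_0,\cdot\,;t+r_0,\cdot)$ is replaced by $1$. Define
$F_y^\circ$ in the same way, keeping only the paths with $|B_{t\pm r_0}-y|\le\rho$, where
$\rho^2:=D^{1/6}r_0\Lambda_{r_0}$. Both are $\cO$-measurable.

By Jensen's inequality, Lemma \ref{L:gain}(a) and \eqref{E:base}, if $D$ is large then
\[
  \E[F\mid\cO,\cG_y]\ge F_y^\circ+k\omega-CD^{1/6}\Lambda_{r_0}\ge F_y^\circ+\tfrac34k\omega .
\]
Call $y$ \emph{pivotal} if $F_y^\circ\ge\E[F\mid\cO]-\frac12k\omega$. Since $F$ and $\cG_y$ are
increasing, their conditional covariance is never negative. Thus
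\begin{equation}\label{E:piv}
  \Cov(F,\one_{\cG_y}\mid\cO)\ge c\,\e^{-k}\omega\,\one\{y\text{ is pivotal}\}.
\end{equation}

We claim that $y_t$ is usually pivotal. Jensen's inequality gives
$F-F^\circ\le\<V_{2r_0}(t-r_0)\>$. It also bounds $F-F^\circ$ from below by an average of $\log W$
against an $\cO$-measurable probability. So $\mathbb E|F-F^\circ|\le C\Lambda_{r_0}$ by Lemma
\ref{L:path} and \eqref{E:rec}, and hence
\[
  \mathbb E\big|F-\E[F\mid\cO]\big|\le C\Lambda_{r_0}.
\]
By Lemma \ref{L:path}, with $\mathbb P$-probability at least $1-CD^{-1/6}$, the unit cubes that contain
$B_{t\pm r_0}$ lie within distance $\rho$ of $y_t$. Let $\mathcal C$ correspond to these two times. On
that event,
\[
  F_{y_t}^\circ\ge F+\log\<\one_{\mathcal C}\>-V_{2r_0}(t-r_0).
\]
By \eqref{E:ent}, \eqref{E:base} and Markov's inequality, $y_t$ fails to be pivotal with probability
at most $CD^{-1/6}$. Fix $D$ so that this is at most $c_1/2$. Then
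\[
  N_t:=\E\sum_{y\in\mathcal A_t}\one\{y\text{ is pivotal}\}
\]
has average at least $c_1/2$ over $t\in[T/4,3T/4]$.

Let $v(t)$ be the variance of $\E[F\mid\cF_{t+r_0}]-\E[F\mid\cF_{t-r_0}]$. By orthogonality of martingale
increments, $\int v(t)\,\d t\le2r_0\Var F$. The events $\cG_y$ are independent of $\cO$, and they split
into boundedly many families of independent events. So Bessel's inequality, \eqref{E:piv} and the
Cauchy--Schwarz inequality give
\begin{align*}
  v(t)&\ge c\sum_y\E\big[\Cov(F,\one_{\cG_y}\mid\cF_{t-r_0})^2\big]\\
  &\ge c\,\e^{-2k}\omega^2\,\E\sum_{y\in\mathcal A_t}\P\{y\text{ is pivotal}\mid\cF_{t-r_0}\}^2
  \ge c\,\e^{-2k}\omega^2\,\frac{N_t^2}{\E|\mathcal A_t|}.
\end{align*}
Integrate over $t$, and use Lemma \ref{L:set} and \eqref{E:rec}:
\[
  C\Lambda_T^2\ge\Var F\ge c\,\frac Mk\,\e^{-2k}\omega^2\,\frac{M^{c_2}}n
  \ge c\,\e^{-3k}M^{c_2}\,\frac{\omega^3}{\Lambda_T}.
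\]
With $c_*\le c_2/6$ in \eqref{E:ksmall}, this gives $\Lambda_T\ge cM^{c_2/6}\omega$. On the other hand,
\eqref{E:rec} and $A_s\le\log M$ give $\Lambda_T\le C\omega_T\log M$. Hence
$\omega_T\ge cM^{c_2/12}\omega$. Since $A_s\ge1$, the proposition follows with $\kappa=c_2/24$.
\end{proof}

\end{document}
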